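\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,final]{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{defi}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\Lam}{\mathcal{L}}
\newcommand{\Wk}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\zz}{\mathbf{z}}

\title{Counting $k$-connected graphs for every $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We solve the enumeration problem for $k$-connected and $k$-edge-connected graphs for every $k$. To our knowledge, it was previously solved only for $k\leq 3$. For fixed $k$, we give a finite system of equations for generating functions that computes the number of labelled $k$-connected graphs with $n$ vertices and $m$ edges in time polynomial in $n$. An equivariant version counts unlabelled graphs in time $e^{O(\sqrt n)}$.

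We use no decomposition into highly connected components. Instead, we show that the laminar families of vertex sets with small boundary form a contractible simplicial complex, and we sum its Euler characteristic over all graphs.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Counting graphs of given connectivity is one of the oldest problems of graphical enumeration, and it is among the unsolved problems listed by Harary and Palmer~\cite[Ch.~10]{HP73}. The first three cases are classical. Connected graphs are counted by taking a logarithm~\cite{Gil56}. The $2$-connected graphs were counted by Ford and Uhlenbeck~\cite{FU56} in the labelled case and by Robinson~\cite{Rob70} in the unlabelled case. The $3$-connected graphs were counted by Walsh~\cite{Wal82a,Wal82b}. For edge-connectivity, see the work of Hanlon and Robinson~\cite{HR82} on bridgeless graphs and of Pootheri~\cite{Poo00} on $3$-edge-connected ones.

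These solutions share one method. A graph is decomposed canonically into components, blocks, or Tutte components~\cite{Tut66}, and the resulting equation between generating functions is inverted. The method is hard to continue, because separators of larger size cross each other in complicated ways. Decompositions along separators of size three and four have been found only recently~\cite{Gro16,CK23,KP25}. We are not aware of any exact count of $k$-connected graphs for $k\geq 4$ other than by generating graphs.

In this article, we treat all $k$ at once. Following Wilf~\cite{Wil82}, see also~\cite{Pak18}, we measure a counting formula by the time needed to evaluate it.

\begin{thm*}[Theorem~\ref{thm:labelled}, Theorem~\ref{thm:regular}]
Fix $k$. The number of labelled $k$-connected graphs with $n$ vertices and $m$ edges is given by an explicit finite system of equations, and can be computed in time polynomial in $n$. The same holds for $k$-edge-connected graphs, and for the $d$-regular graphs in either class when $d$ is fixed.
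\end{thm*}

\noindent In particular, the probability that the random graph $G(n,p)$ is $k$-connected is a polynomial in $p$ that can be written down in polynomial time. The case of cubic graphs is due to Wormald~\cite{Wor79}.

\begin{thm*}[Theorem~\ref{thm:unlabelled}]
Fix $k$. The numbers of unlabelled $k$-connected and $k$-edge-connected graphs with $n$ vertices and $m$ edges can be computed in time $e^{O(\sqrt n)}$.
\end{thm*}

\noindent Up to the constant in the exponent, this is the cost of P\'olya's formula for the number of all unlabelled graphs.\\

Let us briefly describe the method. Call a non-empty set of vertices \textit{weak} if it has fewer than $k$ neighbours and at least $k$ other vertices lie beyond these neighbours. A large graph is $k$-connected exactly when it has no weak set. Plain inclusion--exclusion over weak sets is of no use, since they overlap arbitrarily. Our main observation is that all the overlapping terms can be discarded. Recall that a family of sets is \textit{laminar} if any two members are nested or disjoint.

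\begin{thm*}[Theorem~\ref{thm:contractible}, Corollary~\ref{cor:inversion}]
Let $G$ be a graph with at least $4k$ vertices. If $G$ is not $k$-connected, then the simplicial complex of laminar families of weak sets is contractible. Consequently,
\[
\sum_{\Lam}(-1)^{|\Lam|}=\begin{cases}1,&\text{if $G$ is $k$-connected},\\0,&\text{otherwise},\end{cases}
\]
where $\Lam$ ranges over all laminar families of weak sets, including the empty one.
\end{thm*}

Summing over $G$, we are left with a signed count of pairs $(G,\Lam)$. No connectivity condition remains in this count: we only ask that each member of $\Lam$ has few neighbours. Disjoint members may still be adjacent, so the pairs are not tree-like. But each member meets the rest of the graph in one of boundedly many ways, and this is enough for a recursion.

The ingredients have well-known relatives. Our uncrossing arguments are of the kind used for atoms and fragments by Mader~\cite{Mad71}, and the blocks of Section~\ref{subsec:contractible} are close to the extreme sets of connectivity theory~\cite{NI08}. Inequalities of the same kind prove the contractibility of complexes of compatible splits in the work of Culler and Vogtmann~\cite{CV86}. The recursion in Section~\ref{subsec:splicings}, which remembers only how many objects there are of each type, is a standard device for graphs with local constraints; see~\cite{Kuz21} for a general result in this direction.

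We do not claim that our formulas are practical. The number of equations is doubly exponential in $k$, and so is our bound on the exponent of the running time. For $k\leq3$ the classical formulas are much faster.

\subsection*{Organisation} In Section~\ref{sec:laminar}, we prove the contractibility theorem. In Section~\ref{sec:pieces}, we describe how a graph with a laminar family is glued from smaller ones. In Section~\ref{sec:labelled}, we count labelled graphs. In Section~\ref{sec:unlabelled}, we count unlabelled graphs.

\section{Laminar complexes}\label{sec:laminar}
In this section, we attach a simplicial complex to a graph and show that it is either empty or contractible. We fix an integer $k\geq1$ for the rest of the paper, and all implicit constants may depend on it.

\subsection{Weak sets}
All graphs are finite and simple. Let $G$ be a graph with vertex set $V$, and let $n=|V|$. For $A\subseteq V$, let $N(A)$ be the set of vertices outside $A$ that have a neighbour in $A$, and put
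\[
\nu(A)=|N(A)|,\qquad A^*=V\setminus(A\cup N(A)).
\]
Let $\delta(A)$ be the number of edges with exactly one end in $A$. Directly from the definitions, we have
\[
N(A^*)\subseteq N(A),\qquad (A\cup B)^*=A^*\cap B^*,\qquad A\subseteq B\ \Rightarrow\ B^*\subseteq A^*.
\]
We treat two problems in parallel. In the \textit{vertex case} we put $f=\nu$, and in the \textit{edge case} we put $f=\delta$. The following inequalities are standard.

\begin{lemma}\label{lem:submod}
For all $A,B\subseteq V$, we have
\begin{gather}
f(A\cap B)+f(A\cup B)\leq f(A)+f(B),\label{eq:sub}\\
\nu(A\cap B^*)+\nu(A^*\cap B)\leq \nu(A)+\nu(B).\label{eq:posi}
\end{gather}
\end{lemma}
\begin{proof}
For $\delta$, inequality~\eqref{eq:sub} is checked edge by edge. The function $|A\cup N(A)|$ is the size of a union of sets indexed by $A$, so it is submodular. Subtracting $|A|$ gives~\eqref{eq:sub} for $\nu$.

A vertex of $N(A\cap B^*)$ lies in $A\cup N(A)$ and not in $B$. If it lies in $A$, then it is not in $B^*$, so it is in $N(B)$. Hence
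\[
N(A\cap B^*)\subseteq (N(A)\setminus B)\cup(N(B)\cap A),\qquad N(A^*\cap B)\subseteq (N(B)\setminus A)\cup(N(A)\cap B),
\]
the second inclusion by symmetry. The sizes of the four sets on the right add up to $\nu(A)+\nu(B)$.
\end{proof}

\begin{defi}
A non-empty set $A\subseteq V$ is weak if $f(A)<k$ and, in addition, $|A^*|\geq k$ in the vertex case, or $A\neq V$ in the edge case. We denote by $\Wk(G)$ the family of weak sets.
\end{defi}

The additional condition passes to subsets. So, \textit{a non-empty subset $Z$ of a weak set is weak as soon as $f(Z)<k$}. We shall use this without further mention.

\begin{lemma}\label{lem:noweak}
Let $n\geq4k$. Then $\Wk(G)$ is empty if and only if $G$ is $k$-connected in the vertex case, or $k$-edge-connected in the edge case.
\end{lemma}
\begin{proof}
The edge case is the definition. In the vertex case, if $A$ is weak, then $N(A)$ separates $A$ from $A^*$. Conversely, suppose that removing a set $S$ with $|S|<k$ leaves two non-empty sets $A,B$ with no edge between them and $|A|\leq|B|$. Then $N(A)\subseteq S$ and $|A^*|\geq|B|\geq (n-k+1)/2\geq k$, so $A$ is weak.
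\end{proof}

\subsection{Contractibility}\label{subsec:contractible}
For a family $\I$ of non-empty sets, let $\Delta(\I)$ be the simplicial complex whose faces are the laminar subfamilies of $\I$.

\begin{theorem}\label{thm:contractible}
Let $n\geq4k$. If $\Wk(G)$ is non-empty, then $\Delta(\Wk(G))$ is contractible.
\end{theorem}

\noindent\textbf{Remark:} It matters that we use sets of vertices and not separations. For the cycle on $n$ vertices and $k=3$, the separators are the diagonals of a polygon, and the families of non-crossing diagonals form a sphere. In $\Delta(\Wk(G))$, on the other hand, every singleton is a cone point.\\

The link of a weak set $X$ splits into a part inside $X$ and a part in which $X$ is contracted to a point. We therefore prove a statement that is stable under both operations.

\begin{defi}
A partition $\B$ of $V$ is firm if $f(Z)\geq f(B)$ for every block $B$ and every non-empty $Z\subseteq B$. A set is $\B$-closed if it is a union of blocks. The closure $\overline Z$ of a set $Z$ is the union of the blocks that meet it.
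\end{defi}

\begin{lemma}\label{lem:closure}
If $\B$ is firm, then $f(\overline Z)\leq f(Z)$ for every $Z\subseteq V$.
\end{lemma}
\begin{proof}
If a block $B$ meets $Z$, then~\eqref{eq:sub} gives $f(Z\cup B)\leq f(Z)+f(B)-f(Z\cap B)\leq f(Z)$. Add the blocks one at a time.
\end{proof}

Fix a total order $\prec$ on subsets of $V$ such that $A\prec B$ whenever $f(A)<f(B)$, and also whenever $f(A)=f(B)$ and $|A|<|B|$. For a partition $\B$ and a set $U$, let $\Wk(U,\B)$ be the family of $\B$-closed weak sets contained in $U$. The partition into singletons is firm, so Theorem~\ref{thm:contractible} is a special case of the following proposition.

\begin{prop}
Let $n\geq4k$. Let $\B$ be a firm partition, and let $U$ be either $V$ or a $\B$-closed weak set. If $\I$ is a non-empty initial segment of $\Wk(U,\B)$ with respect to $\prec$, then $\Delta(\I)$ is contractible.
\end{prop}
\begin{proof}
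We use induction on $|\I|$, the case $|\I|=1$ being clear. Let $X$ be the last member of $\I$, and put $\I'=\I\setminus\{X\}$. The complex $\Delta(\I')$ is contractible by induction. Removing a vertex with contractible link does not change the homotopy type, so it suffices to show that the link of $X$ is contractible. This link is the join $\Delta(\I_{\mathrm{in}})*\Delta(\I_{\mathrm{out}})$, where
\[
\I_{\mathrm{in}}=\{Y\in\I'\mid Y\subseteq X\},\qquad \I_{\mathrm{out}}=\{Y\in\I'\mid Y\supseteq X\text{ or }Y\cap X=\varnothing\}.
\]
A join is contractible if one of its factors is.\\

\noindent\textbf{Step 1:} The family $\I_{\mathrm{in}}$ is an initial segment of $\Wk(X,\B)$. If it is non-empty, we are done by induction. So assume that it is empty. A non-empty $\B$-closed set $Z\subsetneq X$ with $f(Z)\leq f(X)$ would be weak and would precede $X$. Hence
\begin{equation}\label{eq:strict}
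f(Z)>f(X)\quad\text{for every non-empty $\B$-closed }Z\subsetneq X.
\end{equation}
Let $\B'$ be obtained from $\B$ by merging the blocks contained in $X$. For a non-empty set $Z\subseteq X$, Lemma~\ref{lem:closure} and~\eqref{eq:strict} give $f(Z)\geq f(\overline Z)\geq f(X)$. So $\B'$ is firm. The family $\I_{\mathrm{out}}$ consists of the members of $\Wk(U,\B')$ that precede $X$. By induction, it remains to show that $\I_{\mathrm{out}}$ is non-empty.\\

\noindent\textbf{Step 2:} Take any $Y\in\I'$, so that $f(Y)\leq f(X)$. We may assume that $Y\notin\I_{\mathrm{out}}$. Then $X\cap Y$ and $X\setminus Y$ are non-empty $\B$-closed proper subsets of $X$. By~\eqref{eq:strict} we have $f(X\cap Y)>f(X)$, and then~\eqref{eq:sub} gives
\begin{equation}\label{eq:union}
f(X\cup Y)<f(Y)\leq f(X).
\end{equation}
If $X\cup Y$ is weak, it belongs to $\I_{\mathrm{out}}$ and we are done. This always happens when $U$ is weak, since $X\cup Y\subseteq U$. So assume that $U=V$ and that $X\cup Y$ is not weak.

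In the edge case, this means that $X\cup Y=V$. Then $X\setminus Y=V\setminus Y$, so $\delta(X\setminus Y)=\delta(Y)\leq\delta(X)$. This contradicts~\eqref{eq:strict}.\\

\noindent\textbf{Step 3:} In the vertex case, the set $Q=(X\cup Y)^*=X^*\cap Y^*$ has fewer than $k$ elements. All closures below are taken with respect to $\B$.

Suppose that $Q$ is non-empty. Its closure is disjoint from the closed set $X\cup Y$. By Lemma~\ref{lem:closure} and~\eqref{eq:union},
\[
\nu(\overline Q)\leq\nu(Q)\leq\nu(X\cup Y)<\nu(X)<k.
\]
We have $|X\cup Y|=n-|Q|-\nu(X\cup Y)\geq n-2k$. The set $\overline Q{}^{\,*}$ contains $(X\cup Y)\setminus N(\overline Q)$, so it has at least $n-3k\geq k$ elements. Hence $\overline Q$ is weak, and it belongs to $\I_{\mathrm{out}}$.

Suppose that $Q$ is empty. Then $X^*\subseteq Y\cup N(Y)$. Since $|X^*|\geq k>\nu(Y)$, the set $X^*\cap Y$ is non-empty. In the same way, $X\cap Y^*$ is non-empty. The closure of $X\cap Y^*$ lies in $X\setminus Y$, so Lemma~\ref{lem:closure} and~\eqref{eq:strict} give $\nu(X\cap Y^*)>\nu(X)$. By~\eqref{eq:posi}, we get $\nu(X^*\cap Y)<\nu(Y)$. Let $Z$ be the closure of $X^*\cap Y$. Then $Z\subseteq Y\setminus X$ and $\nu(Z)<\nu(Y)\leq\nu(X)$. Hence $Z$ is weak, and it belongs to $\I_{\mathrm{out}}$.
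\end{proof}

\subsection{The inversion formula}
If a permutation $\sigma$ preserves a family of sets $\Lam$, we write $o(\Lam,\sigma)$ for the number of its orbits on $\Lam$.

\begin{cor}\label{cor:inversion}
Let $n\geq4k$, and let $\sigma$ be an automorphism of $G$. Then
\[
\sum_{\Lam}(-1)^{o(\Lam,\sigma)}=\begin{cases}1,&\text{if }\Wk(G)=\varnothing,\\0,&\text{otherwise},\end{cases}
\]
where $\Lam$ ranges over the $\sigma$-invariant laminar subfamilies of $\Wk(G)$, including the empty one. For $\sigma=\mathrm{id}$, the sign is $(-1)^{|\Lam|}$.
\end{cor}
\begin{proof}
The first case is clear. In the second, the augmented chain complex of $\Delta(\Wk(G))$ is acyclic by Theorem~\ref{thm:contractible}. By the Hopf trace formula, the alternating sum of the traces of $\sigma$ on it is zero. An invariant face $\Lam$ contributes $(-1)^{|\Lam|}$ times the sign of $\sigma$ as a permutation of $\Lam$, and this product is $(-1)^{o(\Lam,\sigma)}$.
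\end{proof}

\section{Pieces and their gluing}\label{sec:pieces}
In this section, we cut a graph with a laminar family along the maximal members of the family. We then show that the number of ways to glue the parts back depends on a bounded amount of information about each part.

\subsection{Assemblies and pieces}
Let $0\leq\ell<k$. We call the elements of $[\ell]=\{1,\dots,\ell\}$ \textit{terminals}. A \textit{marking} is a function $\varepsilon\colon[\ell]\to\{1,2\}$, and we write $\varepsilon(W)=\sum_{w\in W}\varepsilon(w)$. Markings serve only to keep track of the number of edges.

\begin{defi}
An assembly on a finite set $P$ with marked terminals $([\ell],\varepsilon)$ consists of a graph $H$ on $P\sqcup[\ell]$ with no edge between terminals, and a laminar family $\Lam$ of non-empty subsets of $P$ such that $f(A)<k$ in $H$ for all $A\in\Lam$. It is a piece if $P\in\Lam$ and every terminal has a neighbour.
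\end{defi}

The \textit{trace} of a vertex $v\in P$ is the set of terminals adjacent to it. The \textit{weight} of an assembly is $(-1)^{|\Lam|}t^{e}$, where $t$ is a variable and
\[
e=2\cdot\#\{\text{edges inside }P\}+\sum_{w\in[\ell]}\varepsilon(w)\deg(w).
\]
Its \textit{profile} is the function on subsets $W\subseteq[\ell]$ given by
\[
p(W)=\min\bigl(k,\ \#\{v\in P\mid v\text{ has trace }W\}\bigr),
\]
and its \textit{type} is the triple $\tau=(\ell,\varepsilon,p)$. There are finitely many types.

We call a type \textit{admissible} if $p\neq0$, every terminal lies in some $W$ with $p(W)>0$, and, in the edge case, $\sum_W|W|\,p(W)<k$. Note that $\nu(P)\leq\ell<k$ always holds, and that the last inequality says exactly that $\delta(P)<k$. So the type of a piece is admissible. Conversely, adding $P$ to $\Lam$ is a bijection from the assemblies of an admissible type $\tau$ with $P\notin\Lam$ to the pieces of type $\tau$. This bijection changes the sign of the weight.

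\subsection{Cutting an assembly}
The \textit{children} of an assembly $(H,\Lam)$ are the maximal members $A_1,\dots,A_r$ of $\Lam$. The vertices in $Z=P\setminus\bigcup_iA_i$ are called \textit{loose}. A \textit{numbered assembly} is an assembly together with bijections $[\ell_i]\to N(A_i)$ for all $i$, where $\ell_i=\nu(A_i)$. Note that $\ell_i\leq f(A_i)<k$ in both cases.

In a numbered assembly, the edges that meet $A_i$ and the members of $\Lam$ contained in $A_i$ form a piece $H_i$ on $A_i$ with terminals $[\ell_i]$. Each terminal of $H_i$ stands for a vertex of another child, a loose vertex, or a terminal of $H$. We record this as follows.

\begin{defi}
A placement relative to $([\ell],\varepsilon)$ is a tuple $\theta=(\tau_\theta,D_\theta,E_\theta,\iota_\theta)$. Here $\tau_\theta=(\ell_\theta,\varepsilon_\theta,p_\theta)$ is an admissible type, $D_\theta$ and $E_\theta$ are disjoint subsets of $[\ell_\theta]$, and $\iota_\theta$ is an injection from the remaining terminals to $[\ell]$. We require that $\varepsilon_\theta$ equals $1$ on $D_\theta$, equals $2$ on $E_\theta$, and equals $\varepsilon\circ\iota_\theta$ on the remaining terminals.
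\end{defi}

The set $D_\theta$ lists the terminals that lie in other children, and $E_\theta$ lists those that are loose. The last requirement defines the marking of $H_i$. For $W\subseteq[\ell_\theta]$, we write $\iota_\theta(W)$ for the image of $W\setminus(D_\theta\cup E_\theta)$.

An edge between two children is seen from both of them, and the two descriptions must agree.

\begin{defi}
Let $H_1,\dots,H_r$ be pieces on disjoint sets $A_1,\dots,A_r$, and let $D_i$ be a set of terminals of $H_i$. A splicing is a collection of injections $\alpha_i\colon D_i\to\bigcup_{j\neq i}A_j$ such that, for all $i\neq j$, $u\in A_i$ and $v\in A_j$, the following conditions are equivalent:
\begin{itemize}
\item $v=\alpha_i(w)$ for a terminal $w\in D_i$ adjacent to $u$ in $H_i$;
\item $u=\alpha_j(w')$ for a terminal $w'\in D_j$ adjacent to $v$ in $H_j$.
\end{itemize}
\end{defi}

\begin{lemma}\label{lem:cut}
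Numbered assemblies on $P$ with marked terminals $([\ell],\varepsilon)$ are in bijection with the following data:
\begin{enumerate}
\item a subset $Z\subseteq P$ and a partition of $P\setminus Z$ into blocks $A_i$;
\item for each block, a placement $\theta_i$ and a piece $H_i$ on $A_i$ of type $\tau_{\theta_i}$;
\item a graph on $Z$, and a subset $W_v\subseteq[\ell]$ for each $v\in Z$;
\item for each block, an injection $E_{\theta_i}\to Z$;
\item a splicing of the pieces $H_i$ along the sets $D_{\theta_i}$.
\end{enumerate}
The weight of the assembly is the product of the weights of the $H_i$, of $t^2$ for each edge inside $Z$, and of $t^{\varepsilon(W_v)}$ for each $v\in Z$.
\end{lemma}
\begin{proof}
We have described how a numbered assembly gives the data, with $W_v$ the trace of $v$. Conversely, the data send the terminals of each $H_i$ injectively to $(P\setminus A_i)\sqcup[\ell]$. Let $H$ be the union of the images of the $H_i$ and of the edges given by~(3), and let $\Lam$ be the union of the laminar families of the $H_i$. By the splicing condition, every edge of $H$ that meets $A_i$ comes from $H_i$. Hence $N(A_i)$ is exactly the image of $[\ell_{\theta_i}]$, and $f(A)$ is the same in $H$ and in $H_i$ for every $A\subseteq A_i$. So we obtain a numbered assembly, and the two constructions are mutually inverse.

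Consider the product of weights. An edge between two children receives a factor $t$ from each of them. An edge from a child to a loose vertex receives $t^2$ from the child. An edge from a child to a terminal $w$ of $H$ receives $t^{\varepsilon(w)}$. The remaining edges and the sign are clearly counted correctly.
\end{proof}

The \textit{census} of a numbered assembly is the pair of vectors $\rr=(r_\theta)$ and $\zz=(z_W)$, where $r_\theta$ is the number of children with placement $\theta$ and $z_W$ is the number of loose vertices with trace $W$. We write $|\rr|$ and $|\zz|$ for the sums of their entries. The census determines the profile of the assembly:
\begin{equation}\label{eq:profile}
p_{\rr,\zz}(W)=\min\Bigl(k,\ z_W+\sum_\theta r_\theta\sum_{W'\colon\iota_\theta(W')=W}p_\theta(W')\Bigr).
\end{equation}
Indeed, the exact numbers of vertices add up in this way, and truncating the summands at $k$ does not change the truncated sum.

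\subsection{Counting splicings}\label{subsec:splicings}

\begin{lemma}\label{lem:splice}
The number of splicings of pieces $H_1,\dots,H_r$ along $D_1,\dots,D_r$ depends only on the multiset of pairs $(\tau_i,D_i)$, where $\tau_i$ is the type of $H_i$. These numbers can be computed for all multisets with $r\leq n$ in time polynomial in $n$.
\end{lemma}
\begin{proof}
For a set $W$ of terminals of $H_i$, let $H_i\langle W\rangle$ be the bipartite graph formed by the edges that meet $W$. Its sides are $W$ and the set of neighbours of $W$ in $A_i$. The profile tells whether the second side has fewer than $k$ vertices. If it does, the profile determines $H_i\langle W\rangle$ up to an isomorphism fixing $W$.

Given a splicing, put $W_{ij}=\alpha_i^{-1}(A_j)$. Every terminal has a neighbour. Therefore, the splicing condition for the pair $\{i,j\}$ says precisely that $\alpha_i$ and $\alpha_j^{-1}$ define an isomorphism
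\[
H_i\langle W_{ij}\rangle\longrightarrow H_j\langle W_{ji}\rangle
\]
that takes terminals to non-terminals and non-terminals to terminals. In particular, $W_{ij}$ is empty if and only if $W_{ji}$ is. Such an isomorphism can exist only if all four sides have fewer than $k$ vertices. So the number of such isomorphisms is a function $g(\tau_i,W_{ij};\tau_j,W_{ji})$, given by a finite table.

The conditions for different pairs are independent once the sets $W_{ij}$ are chosen. Hence the number of splicings is
\begin{equation}\label{eq:M}
M=\sum_{(W_{ij})}\ \prod_{i<j}g(\tau_i,W_{ij};\tau_j,W_{ji}),
\end{equation}
where the sum ranges over all decompositions $D_i=\bigsqcup_{j\neq i}W_{ij}$ into possibly empty parts. This proves the first claim.

To compute $M$, group the terms of~\eqref{eq:M} by the sets $W_{1j}$ and $W_{j1}$. In a non-zero term, they are non-empty for at most $k-1$ indices $j$, so there are $O(n^{k-1})$ groups. Each group contributes $\prod_jg(\tau_1,W_{1j};\tau_j,W_{j1})$ times the value of $M$ on the multiset of pairs $(\tau_j,D_j\setminus W_{j1})$ with $j\geq2$. The value on the empty multiset is $1$. There are boundedly many possible pairs $(\tau,D)$, hence polynomially many multisets of size at most $n$. We tabulate $M$ on all of them in order of size.
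\end{proof}

We write $M(\rr)$ for the number of splicings of a family of pieces whose placements are counted by $\rr$.

\section{Labelled graphs}\label{sec:labelled}
In this section, we derive the system of equations and prove the first theorem of the introduction.

\subsection{The system of equations}
For an admissible type $\tau$, let
\[
\Phi_\tau(x,t)=\sum_{s\geq1}\frac{x^s}{s!}\cdot(\text{total weight of the pieces of type $\tau$ on a fixed set of size $s$}).
\]
For marked terminals $([\ell],\varepsilon)$ and a census $(\rr,\zz)$ relative to them, put $z=|\zz|$ and
\begin{equation}\label{eq:R}
R_{\rr,\zz}(\Phi)=M(\rr)\,(1+t^2)^{\binom z2}\prod_{W\subseteq[\ell]}\frac{\bigl(x\,t^{\varepsilon(W)}\bigr)^{z_W}}{z_W!}\ \prod_\theta\frac1{r_\theta!}\left(\frac{(z)_{|E_\theta|}\,\Phi_{\tau_\theta}}{\ell_\theta!}\right)^{r_\theta},
\end{equation}
where $(z)_e=z(z-1)\cdots(z-e+1)$.

\begin{prop}\label{prop:system}
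For every admissible type $\tau=(\ell,\varepsilon,p)$, we have
\begin{equation}\label{eq:system}
\Phi_\tau=-\sum_{\rr,\zz}R_{\rr,\zz}(\Phi),
\end{equation}
where the sum ranges over the censuses relative to $([\ell],\varepsilon)$ with $p_{\rr,\zz}=p$ and $(|\rr|,|\zz|)\neq(1,0)$. These equations express the coefficient of $x^s$ in each $\Phi_\tau$ through coefficients of lower degree.
\end{prop}
\begin{proof}
Divide the weight of each numbered assembly by $\prod_i\ell_i!$, so that all numberings of one assembly together have the weight of this assembly. By Lemma~\ref{lem:cut} and the product rule, $R_{\rr,\zz}(\Phi)$ is then the exponential generating function of the numbered assemblies with census $(\rr,\zz)$. Indeed, $(1+t^2)^{\binom z2}$ counts the graphs on $Z$, the falling factorials count the injections in item~(4), and $M(\rr)$ counts the splicings by Lemma~\ref{lem:splice}.

The assembly has type $\tau$ if and only if $p_{\rr,\zz}=p$. Its family contains $P$ if and only if there is one child and no loose vertex. Adding $P$ to the remaining assemblies of type $\tau$ gives all pieces of this type, with the opposite sign. This proves~\eqref{eq:system}.

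Every term of the sum has a loose vertex or at least two children, and the series $\Phi_\tau$ have no constant term. This gives the last claim.
\end{proof}

\subsection{The count}
For a given $n$, let $\Phi^{(n)}_\tau$ be the truncation of $\Phi_\tau$ to degree at most $n-k-\ell$ in $x$ in the vertex case, where $\tau=(\ell,\varepsilon,p)$. In the edge case, truncate to degree at most $n-1$.

\begin{theorem}\label{thm:labelled}
Let $c_k(n,m)$ be the number of labelled graphs with $n$ vertices and $m$ edges that are $k$-connected in the vertex case, or $k$-edge-connected in the edge case. For $n\geq4k$, we have
\begin{equation}\label{eq:count}
\sum_mc_k(n,m)\,t^{2m}=n!\,[x^n]\sum_{\rr,\zz}R_{\rr,\zz}\bigl(\Phi^{(n)}\bigr),
\end{equation}
where the sum ranges over all censuses relative to the empty set of terminals. For fixed $k$, the numbers $c_k(n,m)$ can be computed in time polynomial in $n$.
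\end{theorem}
\begin{proof}
By Lemma~\ref{lem:noweak} and Corollary~\ref{cor:inversion}, the left hand side is the sum of $(-1)^{|\Lam|}t^{2|E(G)|}$ over all graphs $G$ on a fixed set $V$ of size $n$ and all laminar families $\Lam\subseteq\Wk(G)$. Such a pair is the same as an assembly on $V$ without terminals whose children are weak, since smaller members of $\Lam$ are then weak automatically. In the vertex case, a child $A$ is weak if and only if $|A|\leq n-k-\nu(A)$. In the edge case, it is weak if and only if $|A|\leq n-1$. So~\eqref{eq:count} follows from the interpretation of $R_{\rr,\zz}$ in the proof of Proposition~\ref{prop:system}.

Let us estimate the time. The numbers of types and placements depend only on $k$. Only censuses with $|\rr|+|\zz|\leq n$ contribute to degrees at most $n$, and there are polynomially many of them. The numbers $M(\rr)$ are supplied by Lemma~\ref{lem:splice}. We solve~\eqref{eq:system} degree by degree and substitute into~\eqref{eq:count}. This takes polynomially many operations on polynomials of degree at most $n$ in $x$ and $O(n^2)$ in $t$. There are $2^{O(n^2)}$ assemblies on a set of size at most $n$, and all denominators divide a fixed power of $n!\,(k!)^n$. So all numbers have polynomially many digits. The finitely many cases $n<4k$ are handled directly.
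\end{proof}

\noindent\textbf{Example:} Let $k=1$. There is one admissible type and one placement, and $M(\rr)=1$. Let $\mathcal G=\sum_z(1+t^2)^{\binom z2}x^z/z!$ be the series of all graphs. Equation~\eqref{eq:system} reads
\[
\Phi=-\bigl(\mathcal G\,e^{\Phi}-1-\Phi\bigr),
\]
so $\Phi=-\log\mathcal G$. The right hand side of~\eqref{eq:count} is $n!\,[x^n](\mathcal Ge^{\Phi}-\Phi)=n!\,[x^n]\log\mathcal G$. We recover the classical formula for connected graphs.

\subsection{Regular graphs}
Corollary~\ref{cor:inversion} holds for each graph separately, so we may also sum it over a smaller class.

\begin{theorem}\label{thm:regular}
Fix $k$ and $d$. The numbers of labelled $k$-connected and $k$-edge-connected $d$-regular graphs with $n$ vertices can be computed in time polynomial in $n$.
\end{theorem}
\begin{proof}
We put $t=1$ and keep only the assemblies in which every vertex of $P$ has degree $d$. This condition is inherited by the pieces $H_i$, since they contain all edges that meet $A_i$. We truncate profiles at $h=\max(k,d+1)$ in place of $k$.

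When cutting an assembly, we now treat each loose vertex as a child of a second kind: a star with one centre, $d$ terminals, and the empty laminar family. Its generating function is $x$. Placements are defined for both kinds of children, with $E_\theta=\varnothing$, and they record the kind. All edges between different children are described by the splicing. Lemma~\ref{lem:cut} holds with $Z=\varnothing$, and Lemma~\ref{lem:splice} holds with $h$ in place of $k$, since every child has fewer than $h$ terminals.

So~\eqref{eq:system} and~\eqref{eq:count} hold with $\zz=0$. In~\eqref{eq:system} we exclude only the censuses consisting of a single child of the first kind, and in~\eqref{eq:count} we truncate only the series of the first kind. The recursion is still triangular, and the time estimate is unchanged.
\end{proof}

\section{Unlabelled graphs}\label{sec:unlabelled}
In this section, we repeat the construction for graphs with a chosen automorphism and apply Burnside's lemma. This is where we need the contractibility in Theorem~\ref{thm:contractible}, and not only its Euler characteristic. For the underlying form of P\'olya theory, we refer to~\cite{BLL98}.

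\subsection{Symmetric pieces}
A \textit{symmetric assembly} is an assembly $(H,\Lam)$ with an automorphism $\sigma$ of $H$ that preserves $P$, $\Lam$ and the marking. It may permute the terminals. Its weight is $(-1)^{o(\Lam,\sigma)}t^e$, with the same $e$ as before. Call a trace \textit{large} if at least $k$ vertices of $P$ have it.

\begin{defi}
The skeleton of a symmetric assembly consists of its type, the permutation $\pi=\sigma|_{[\ell]}$, and the set $S$ of vertices of $P$ whose trace is not large, together with their traces and the permutation $\sigma|_S$. Skeletons are considered up to renaming the elements of $S$.
\end{defi}

Since $|S|<k2^k$, there are finitely many skeletons. For a skeleton $\kappa$ of admissible type, let
\[
\Psi_\kappa(x,t)=\sum_{s\geq1}\frac{x^s}{s!}\cdot\left(\begin{array}{c}\text{total weight of the symmetric pieces}\\ \text{with skeleton $\kappa$ on a fixed set of size $s$}\end{array}\right).
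\]

Fix $(\ell,\varepsilon,\pi)$, and consider a symmetric assembly with these terminal data. In each orbit of loose vertices, choose a base vertex. In each orbit of children, choose a base child $A$ and a numbering of $N(A)$. If the orbit has length $a$, we transport this numbering to $\sigma A,\dots,\sigma^{a-1}A$. Then $\sigma^a$ makes the piece on $A$ symmetric. Let $\eta$ denote the pair formed by its skeleton $\kappa_\eta$ and its placement, and let $\ell_\eta$ be its number of terminals. The pairs that can occur for given $a$ are those in which the permutation of terminals preserves $D$ and $E$ and corresponds to $\pi^a$ under $\iota$. For $0\leq b<a$, the placement of $\sigma^bA$ is obtained from that of $A$ by replacing $\iota$ with $\pi^b\circ\iota$.

The \textit{symmetric census} $(\rr,\zz)$ records the number $r_{a,\eta}$ of orbits of children of length $a$ with base pair $\eta$, and the number $z_{a,W}$ of orbits of loose vertices of length $a$ with base trace $W$. Here $\pi^aW=W$. The \textit{size} of the census is $\sum a\,r_{a,\eta}+\sum a\,z_{a,W}$. A census is an integer partition whose parts carry one of boundedly many colours. So there are $e^{O(\sqrt n)}$ censuses of size at most $n$.

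From a census we build its \textit{frame}. For each orbit of children of length $a$, take $a$ copies of its skeleton with their placements. Let $\sigma$ map each copy identically to the next, and the last one to the first by the permutations of the skeleton. Add the cycles of loose vertices with their traces. The frame of a census of size at most $n$ has $O(n)$ elements.

\begin{lemma}\label{lem:frame}
The symmetric census determines the following:
\begin{enumerate}
\item the skeleton $\kappa_{\rr,\zz}$ of the assembly;
\item the total weight $C_{\rr,\zz}(t)$ of the $\sigma$-invariant choices of a graph on $Z$, of injections $E_{\theta_i}\to Z$, and of a splicing. Here each edge inside $Z$ has weight $t^2$.
\end{enumerate}
Both can be computed for all censuses of size at most $n$ in time $e^{O(\sqrt n)}$.
\end{lemma}
\begin{proof}
(1) A trace $W$ is large if and only if a large trace of some child is mapped to $W$, or at least $k$ vertices of the frame receive the trace $W$. If $W$ is not large, all vertices with this trace belong to the frame, where the action of $\sigma$ is known.

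(2) The three choices are independent. The invariant graphs on $Z$ contribute $\prod_O(1+t^{2|O|})$, where $O$ ranges over the orbits of $\sigma$ on two-element subsets of $Z$. An invariant system of injections is determined by its values on the base children. For an orbit of length $a$, we count the injections $E\to Z$ that commute with $\sigma^a$ by trying all $O(n^k)$ of them.

It remains to count the invariant splicings. By the proof of Lemma~\ref{lem:splice}, the set $\alpha_i(W_{ij})$ consists of all neighbours of $W_{ji}$ in $H_j$, and it has fewer than $k$ elements. So none of its vertices has a large trace in $H_j$. Hence every splicing takes values in the frame. The splicing condition and the invariance can be checked on the frame, because the skeletons also record which traces are large. Thus the number of invariant splicings depends only on the multiset of triples $(a,\kappa,D)$ describing the orbits of children.

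We compute it by removing one orbit, with base child $i$. Every pair of children that meets this orbit is a translate of a pair $\{i,j\}$. So the part of an invariant splicing that involves the orbit is determined by $\alpha_i$ and by the maps $\alpha_j|_{W_{ji}}$ for the at most $k-1$ children $j$ met by $\alpha_i$. There are polynomially many candidates for these maps. For each candidate, we form all its translates under $\sigma$. We check in polynomial time that they define injective partial maps, that they add nothing to the chosen maps between $i$ and the other children, and that they satisfy the splicing condition. What is left to choose is an invariant splicing of the remaining children along their unused terminals. This is an instance of the same problem for a smaller multiset of triples. There are $e^{O(\sqrt n)}$ such multisets, and we tabulate the answer on all of them.
\end{proof}

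\subsection{The count}
For a symmetric census, put
\[
\widetilde R_{\rr,\zz}(\Psi)=C_{\rr,\zz}(t)\prod_{a,W}\frac1{z_{a,W}!}\left(\frac{x^at^{a\varepsilon(W)}}a\right)^{z_{a,W}}\prod_{a,\eta}\frac1{r_{a,\eta}!}\left(\frac{\Psi_{\kappa_\eta}(x^a,t^a)}{a\,\ell_\eta!}\right)^{r_{a,\eta}}.
\]
Let $\Psi^{(n)}_\kappa$ be the truncation of $\Psi_\kappa$ defined in the same way as $\Phi^{(n)}_\tau$.

\begin{theorem}\label{thm:unlabelled}
For every skeleton $\kappa$ of admissible type, we have
\begin{equation}\label{eq:symsystem}
\Psi_\kappa=-\sum_{\rr,\zz}\widetilde R_{\rr,\zz}(\Psi),
\end{equation}
where the sum ranges over the symmetric censuses with $\kappa_{\rr,\zz}=\kappa$, except those with a single child and no loose vertex.

Let $u_k(n,m)$ be the number of isomorphism classes of graphs with $n$ vertices and $m$ edges that are $k$-connected in the vertex case, or $k$-edge-connected in the edge case. For $n\geq4k$, we have
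\begin{equation}\label{eq:symcount}
\sum_mu_k(n,m)\,t^{2m}=[x^n]\sum_{\rr,\zz}\widetilde R_{\rr,\zz}\bigl(\Psi^{(n)}\bigr),
\end{equation}
where the sum ranges over all symmetric censuses relative to the empty set of terminals. For fixed $k$, the numbers $u_k(n,m)$ can be computed in time $e^{O(\sqrt n)}$.
\end{theorem}
\begin{proof}
Consider an orbit of $a$ children of size $s$ on a given set of size $as$, with a base child and a numbering. It is specified by an ordered partition into $a$ blocks, by the $a-1$ bijections between consecutive blocks, and by a symmetric piece on the first block. The partition and the bijections can be chosen in $(as)!/s!$ ways. The exponent of $t$ is multiplied by $a$. The sign is that of the base piece, since the $\sigma$-orbits of members of $\Lam$ in these children correspond to the $\sigma^a$-orbits in the base child. So such orbits have the exponential generating function $\Psi_{\kappa_\eta}(x^a,t^a)$. In the same way, cycles of loose vertices with a base vertex have the generating function $x^at^{a\varepsilon(W)}$.

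We divide by $a\,\ell_\eta!$ and by $a$, respectively, to compensate for the choices. By Lemma~\ref{lem:cut} and Lemma~\ref{lem:frame}, the series $\widetilde R_{\rr,\zz}(\Psi)$ then counts the symmetric assemblies with the given census. Adding $P$ to $\Lam$ adds one orbit, so~\eqref{eq:symsystem} follows as in Proposition~\ref{prop:system}. In each of its terms, every child is a proper subset of $P$. Hence it determines the series $\Psi_\kappa$ degree by degree.

By Burnside's lemma, the left hand side of~\eqref{eq:symcount} equals $\frac1{n!}\sum t^{2|E(G)|}$, where the sum ranges over the pairs of a graph $G$ of the required connectivity on a fixed set of size $n$ and an automorphism $\sigma$ of $G$. By Lemma~\ref{lem:noweak} and Corollary~\ref{cor:inversion}, we may instead sum $(-1)^{o(\Lam,\sigma)}t^{2|E(G)|}$ over all graphs $G$, all automorphisms $\sigma$, and all invariant laminar families $\Lam\subseteq\Wk(G)$. These triples are the symmetric assemblies without terminals whose children are weak. As in Theorem~\ref{thm:labelled}, the last condition is imposed by the truncation. This proves~\eqref{eq:symcount}.

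Only censuses of size at most $n$ contribute to degrees at most $n$. There are $e^{O(\sqrt n)}$ of them, and Lemma~\ref{lem:frame} supplies their coefficients. Each term is then evaluated in polynomial time, with numbers of polynomially many digits as before.
\end{proof}

\end{document}
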